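\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{{\cal L}}
\newcommand{\be}{{\bf e}}
\newcommand{\ld}{\lesssim_d}
\newcommand{\pf}{\noindent{\bf Proof}\\}
\def\phi{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Logarithmic Stability for the Magnetic Schr\"odinger Equation in a Ball From Measurements on Any Boundary Set of Positive Measure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
Let $\Omega$ be a ball in $\R^n$, $n\geq3$, and let $E\subset\partial\Omega$ be any measurable set of positive measure. We prove that the Dirichlet to Neumann (DN) map, with inputs and outputs both restricted to $E$, determines the magnetic field and the electric potential with a $\log$-type stability estimate. This type of estimate is optimal even for full data. The set $E$ may be nowhere dense, and the constant depends on $E$ only through its measure. The magnetic potential is Lipschitz, the electric potential is bounded, and neither is assumed known on or near the boundary. The proof uses complex geometric optics (CGO) solutions whose Dirichlet data lie in an exponentially small piece of $E$.

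\section{Introduction}
Let $n\geq3$ and let $\Omega\subset\R^n$ be the unit ball, with outer normal $\nu$. We study the operator
\[H_{W,q}=(D+W)^2+q,\qquad D=-i\nabla,\qquad W\in W^{1,\infty}(\Omega;\R^n),\quad q\in L^\infty(\Omega),\]
always assuming that $0$ is not a Dirichlet eigenvalue. The DN map $\Lambda_{W,q}$ takes the boundary value of a solution of $H_{W,q}u=0$ to $(\partial_\nu+iW\cdot\nu)u$.

A nowhere dense set supports no nonzero continuous function, so we use bounded Dirichlet data. The solution $u_f$ with data $f\in L^\infty(\partial\Omega)$ is the harmonic extension of $f$ plus an element of $H^1_0(\Omega)$. It is $H^2$ up to the boundary away from ${\rm supp}\,f$. Hence
\[\langle\Lambda_{W,q}f,g\rangle=\int_{\partial\Omega}g\,\partial_\nu u_f\]
is defined for bounded $f,g$ with disjoint supports. Given two pairs of coefficients, write $\Lambda_l=\Lambda_{W_l,q_l}$. For a measurable $E\subset\partial\Omega$ with indicator function $I_E$, set
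\[\|\Lambda_1-\Lambda_2\|_E=\sup\big\{|\langle(\Lambda_1-\Lambda_2)f,g\rangle|:\ |f|,|g|\leq I_E,\ {\rm supp}\,f\cap{\rm supp}\,g=\emptyset\big\}.\]
This quantity involves only the Schwartz kernels of the DN maps on $E\times E$, off the diagonal.

For $W=0$, uniqueness from full data is due to Sylvester-Uhlmann \cite{SU} and $\log$-type stability to Alessandrini \cite{A}. Partial data were treated in \cite{BU,KSU,I,KS}. The stability estimates of \cite{HW,CDR} for partial data are of $\log\log$-type. A single logarithm is known when the inaccessible boundary is flat or spherical \cite{HW2}, or when the coefficient is known near the boundary \cite{AK}.

With a magnetic potential, uniqueness of $dW$ and $q$ was proved in \cite{Sun,NSU} for full data and in \cite{FKSU,KLU} for partial data. Tzou \cite{T} proved a $\log$-type estimate for full data, and a $\log\log$-type estimate for arbitrary inputs with outputs on a little more than half of the boundary. He asked whether one logarithm suffices for partial data. Later estimates include \cite{BJ,P,PRT,ZY}. Very recently, uniqueness from an arbitrary open patch was established for smooth metrics in \cite{O} and for magnetic Schr\"odinger operators on manifolds in \cite{CFKU}; see also \cite{FK}.

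In all these works the measurements are made on open sets. In the plane, point measurements suffice when the conductivity is constant near the boundary, because the data are then analytic \cite{HPS}. No such analyticity is available here. One cannot extend the domain across a nowhere dense set either, as is done across the patch in \cite{CFKU}. Moreover, unique continuation from such a set fails: for $n\geq3$ a nonzero harmonic function can vanish, together with its gradient, on a boundary set of positive measure \cite{BW,Wa}. We show that on the ball the inverse problem nevertheless has the same type of stability as with full data.

\begin{theorem}\label{main}
There is $\sigma=\sigma(n)>0$ with the following property. For all $M,m>0$ there is $C=C(n,M,m)$ such that
\[\|d(W_1-W_2)\|_{H^{-1}(\Omega)}+\|q_1-q_2\|_{H^{-1}(\Omega)}\leq C\,\big|\log\|\Lambda_1-\Lambda_2\|_E\big|^{-\sigma}\]
whenever $\|W_l\|_{W^{1,\infty}},\|q_l\|_{L^\infty}\leq M$ $(l=1,2)$, the measurable set $E\subset\partial\Omega$ satisfies $|E|\geq m$, and $\|\Lambda_1-\Lambda_2\|_E\leq1/2$.
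\end{theorem}
By Mandache's examples \cite{M}, no modulus better than a power of the logarithm is possible, even for $W=0$ and $E=\partial\Omega$. We also describe exactly when the data coincide.
\begin{theorem}\label{unique}
Let $|E|>0$. Then $\|\Lambda_1-\Lambda_2\|_E=0$ if and only if $q_1=q_2$ and $W_1-W_2=\nabla\psi$ for a real $\psi\in W^{2,\infty}(\Omega)$ with $e^{i\psi}=1$ almost everywhere on $E$.
\end{theorem}
Our proof needs the domain to be a ball. It relies on the fact that for $a,b\in\partial\Omega$ the limiting Carleman weight $\log(|x-b|/|x-a|)$ has zero normal derivative on the boundary. We do not settle the problem for measurable sets on general domains.

The article has three parts. In part I we send two boundary points $a,b$ to the ends of a cylinder. We construct solutions which behave like a multipole of high order $j$ at $a$ and concentrate on a two-sphere through $a$ and $b$. The logarithmic weights come from \cite{KSU,FKSU}, the reflection from \cite{I,KLU}, the use of Gaussian beams on a cylinder from \cite{KS}, and the conjugation of first order terms from \cite{NU,Sa}. We then replace the pole by Dirichlet data in $E\cap B(a,\delta)$. By the Remez inequality this costs a factor $C^j$, which is harmless when $\delta$ is exponentially small.

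In part II these solutions give integrals of $W_1-W_2$ over the two-spheres that meet $E$ twice. When a well chosen point is sent to infinity, these spheres become all two-planes, apart from a set of small measure. The two-plane transform can then be inverted with a polynomial loss. No analytic continuation is needed, so no second logarithm appears. Part III treats the electric potential.

\section*{PART I - CGO Solutions With Dirichlet Data in a Measurable Set}
\section{Reduction to a Cylinder}
\subsection{Notation}
Constants $C$, and the constants in $\lesssim$, depend only on $n,M,m$. Exponents $k$ depend only on $n$. Both may change from line to line. Unmarked norms are $L^2$ norms, and we identify vector fields with 1-forms.

By Whitney's extension theorem there is $p\in W^{2,\infty}(\Omega)$, of norm $\lesssim1$, with $p=0$ and $\partial_\nu p=-W\cdot\nu$ on $\partial\Omega$. Adding $\nabla p$ to $W$ does not change the DN map. We therefore assume $W_l\cdot\nu=0$.

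Stereographic projection identifies $\Omega$ with a hemisphere of the round sphere $S^n$, and $\partial\Omega$ with its equator. Under conformal changes $W$ transforms as a 1-form, and $q$ is multiplied by the square of the conformal factor. We extend both evenly across the equator. Then $W$ is Lipschitz on $S^n$.

Fix distinct $a,b\in\partial\Omega$ and let $d=|a-b|$. We write $X\ld Y$ for $X\leq Cd^{-k}Y$, and use $O_d$ in the same way. Take a M\"obius map $x\mapsto y$ of $\Omega$ onto the upper half-space with $|y|=|x-a|/|x-b|$, and write $y=e^{-t}\theta$. Then $\Omega$ becomes $Z_+=\R\times S^{n-1}_+$, and $S^n\setminus\{a,b\}$ becomes $Z=\R\times S^{n-1}$. The point $a$ is at $t=+\infty$ and $b$ is at $t=-\infty$. We denote by $u^*$ the reflection of a function $u$ across $\theta_n=0$.

The Euclidean metric of $\Omega$ is $\omega^2(dt^2+d\theta^2)$, where $\omega=|x-a||x-b|/d$. After multiplying solutions by $\omega^{(n-2)/2}$, the equation becomes $\cL u=0$, where
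\[\cL=(D+A)^2+\tfrac{(n-2)^2}4+V,\qquad |A|+|\nabla A|+|V|\ld e^{-|t|}.\]
Here $A$ is the 1-form $W$, $V=\omega^2q$, and lengths refer to the cylinder. We write
\[\cL=\cL_0+{\cal V},\qquad \cL_0=-\partial_t^2+N^2,\qquad N^2=-\Delta_{S^{n-1}}+\tfrac{(n-2)^2}4.\]
On spherical harmonics of degree $l$, $N$ equals $\mu_l=l+\frac{n-2}2$. The quadratic form of $\cL_0$ is the Dirichlet integral on $\Omega$, so $H^1_0(Z_+)$ corresponds to $H^1_0(\Omega)$.

\subsection{The Transport Equation}
Let $\Gamma\subset S^{n-1}$ be an oriented great circle with arclength $s$.
\begin{lemma}\label{transport}
There is a unique bounded function $\phi=\phi_{A,\Gamma}$ on $\R\times\Gamma$ with
\begin{equation}\label{dbar}
(\partial_t+i\partial_s)\phi=-(A_t+iA_s),\qquad \phi\to0\ \hbox{ as }t\to-\infty.
\end{equation}
It has a limit $\phi(a)$ as $t\to+\infty$. It satisfies $|\phi|\lesssim\|A\|_{L^\infty(S^n)}$, and also $|\phi|\lesssim\sup e^{|t|}|A|$. If $\phi_0(t)$ is the mean of $\phi$ in $s$, then
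\[\|e^{|t|/2}\partial^\beta(\phi-\phi_0)\|\ld1\quad(|\beta|\leq2),\qquad|\phi_0'|+|\phi_0''|\ld e^{-|t|}.\]
\end{lemma}
\pf
Uniqueness is Liouville's theorem. With $F=-(A_t+iA_s)$, the solution is
\begin{equation}\label{cauchy}
\phi(t,s)=\frac1{2\pi}\int_\R\int_0^{2\pi}\frac{F(t-t',s-s')}{1-e^{-t'-is'}}\,ds'dt'.
\end{equation}
This gives the limit and the second bound for $|\phi|$. The surface $(\R\times\Gamma)\cup\{a,b\}$ is a round two-sphere of radius at most $1$ in $S^n$. On it (\ref{dbar}) reads $\bar\partial\phi=-A^{0,1}$, and the Cauchy kernel is $O(1/{\rm dist})$. This gives the first bound.

The Fourier coefficients in $s$ satisfy $(\partial_t-l)\phi_l=F_l$. For $l\neq0$, the operator $\partial_t-l$ conjugated by $e^{\pm t/2}$ has a symbol of size $\gtrsim1+|\xi|+|l|$, where $\xi$ is dual to $t$. The remaining estimates follow. $\square$

\subsection{An Integral Identity}
Let $T>1$. Let $\vartheta(t)$ be a smooth function with bounded derivatives which equals $1/2$ for $|t|\leq T$, $1$ for $t\geq T+1$, and $0$ for $t\leq-T-1$. With $\alpha=A_1-A_2$, define
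\begin{align*}
Q(u,v)=\int_{Z_+}&2i\alpha\cdot\big(\vartheta u\nabla v-(1-\vartheta)v\nabla u\big)\\
&+\big(A_1^2-A_2^2+V_1-V_2-i\,{\rm div}((1-2\vartheta)\alpha)\big)uv.
\end{align*}
For sufficiently regular $u,v$, integration by parts gives
\begin{equation}\label{usual}
Q(u,v)=\int_{Z_+}i\alpha\cdot(u\nabla v-v\nabla u)+(A_1^2-A_2^2+V_1-V_2)uv.
\end{equation}
\begin{lemma}\label{identity}
Let $f,g\in L^\infty(\partial\Omega)$ vanish for $t<T+2$ and for $t>-T-2$ respectively. Let $u$ be the solution for $(W_1,q_1)$ with data $f$, and $v$ the solution for $(-W_2,q_2)$ with data $g$. Then $Q(u,v)=\langle(\Lambda_1-\Lambda_2)f,g\rangle$.
\end{lemma}
\pf
For smooth data this is the usual consequence of Green's formula in $\Omega$ \cite{Sun}, since (\ref{usual}) is conformally invariant. In general, mollify $f$ and $g$. The solutions converge boundedly almost everywhere in $\Omega$, hence in $L^2(Z_+)$. They also converge in $H^2$ on the part of $\Omega$ away from the supports of their data. The definition of $Q$ involves $\nabla u$ only for $t<T+1$ and $\nabla v$ only for $t>-T-1$, so we can pass to the limit. $\square$

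\section{CGO Solutions on the Cylinder}
\subsection{A Right Inverse With Exponential Weights}
We need the same exponential rate at both ends of the cylinder, so we cannot absorb $A$ by convexifying the weight.
\begin{proposition}\label{inverse}
Let $\tau\geq Cd^{-k}$ and $|\tau-\mu_l|\geq1/4$ for all $l$. Then $\cL$ has a right inverse $G_\tau:e^{\tau t}L^2(Z)\to e^{\tau t}H^2(Z)$ which maps odd functions to odd functions and satisfies
\[\tau\|e^{-\tau t}G_\tau F\|+\|e^{-\tau t}\nabla G_\tau F\|\lesssim\|e^{-\tau t}F\|.\]
\end{proposition}
\pf
Let $h=1/\tau$, and let $H^l_h$ denote the semiclassical Sobolev spaces. Then
\[P:=h^2e^{-\tau t}\cL e^{\tau t}=P_0+2hA\cdot(hD-i\,dt)+O_d(h^2),\qquad P_0=(hD_t-i)^2+h^2N^2.\]
On joint eigenfunctions of $hD_t$ and $N$, $P_0$ is multiplication by $(\xi_0-i+ih\mu_l)(\xi_0-i-ih\mu_l)$, with $\xi_0\in\R$. Hence $P_0$ is invertible and
\begin{equation}\label{free}
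h\|w\|_{H^2_h}+\|hD_tw\|+\|(h^2N^2-1)w\|\lesssim\|P_0w\|.
\end{equation}

Let $\kappa>0$ be a small constant, independent of $d$. Mollify $A$ to get $A^\sharp$ with $|A-A^\sharp|\leq\kappa e^{-|t|}$. For fixed $\kappa$, each derivative of $A^\sharp$ is $O_d(e^{-|t|})$. Apply (\ref{cauchy}) to $A^\sharp$ on every great circle. This gives a smooth function $\Phi(t,\theta,\xi)$ on $\R\times S^*S^{n-1}$, with each derivative $O_d(1)$, such that
\begin{equation}\label{symboltransport}
(\partial_t+\tfrac i2H_{|\xi|^2})\Phi=-(A^\sharp_t+iA^\sharp\cdot\xi).
\end{equation}
Here $H_{|\xi|^2}$ is the Hamilton field. The two bounds in lemma \ref{transport}, applied to $A$ and to $A-A^\sharp$, give $|\Phi|\lesssim1$ independently of $d$ and $\kappa$.

Extend $\Phi$ homogeneously in $\xi$ and cut it off to a neighbourhood of $|\xi|=1$. Let $K={\rm Op}_h(e^{i\Phi})$, a $t$-dependent semiclassical operator on $S^{n-1}$. Its norm on $L^2(Z)$ and on $H^1_h(Z)$ is at most $C\sup|e^{i\Phi}|+O_d(h^{1/2})$, and ${\rm Op}_h(e^{-i\Phi})$ inverts it up to $O_d(h)$. So for $h\leq d^k/C$ the norms of $K$ and $K^{-1}$ are bounded independently of $d$ and $\kappa$. The symbol calculus gives
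\[\big(P_0+2hA^\sharp\cdot(hD-i\,dt)\big)Kw-KP_0w=h\,{\rm Op}_h(\rho)w+O_d\big(h\|hD_tw\|+h^2\|w\|_{H^1_h}\big)\]
in $L^2$, where
\[\rho=-2ie^{i\Phi}\big[(\partial_t+\tfrac i2H_{|\xi|^2})\Phi+A^\sharp_t+iA^\sharp\cdot\xi\big].\]
By (\ref{symboltransport}), $\rho$ is $|\xi|^2-1$ times a symbol of order $-1$. Thus (\ref{free}) bounds the right side by $O_d(h)\|P_0w\|$, and
\[PKP_0^{-1}=K+O(\kappa)+O_d(h)\quad\hbox{on }L^2(Z).\]
Choose first $\kappa$ and then $h$ small. A Neumann series inverts this operator, so $P$ has a right inverse $L^2\to H^1_h$ of norm $\lesssim1/h$, with range in $H^2$. This is the stated estimate. Since $\cL$ commutes with the reflection, for odd $F$ we may take the odd part of the solution. $\square$

\subsection{Gaussian Beams}
Write $\Gamma=\{\cos s\,\be+\sin s\,\be'\}$. Let $X$ be the infinitesimal rotation of the plane of $\Gamma$, so that $X=\partial_s$ on $\Gamma$. Let $\varrho(\theta)$ be the distance from $\theta$ to $\Gamma$. For a large integer $j$, let $\lambda=\mu_j$, and let $Y$ be the $L^2(S^{n-1})$-normalized multiple of $(\theta\cdot(\be+i\be'))^j$. Then
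\begin{equation}\label{beam}
\|\varrho Y\|\lesssim j^{-1/2},\qquad\|\nabla Y-ijYX\|^2\leq(n-2)j.
\end{equation}
The first estimate is a beta integral. The second follows by expanding the square and using $XY=ijY$, $|X|\leq1$ and $\|\nabla Y\|^2=j(j+n-2)$. Both $|Y|$ and $|\nabla Y-ijYX|$ are invariant under the flow of $X$.

Let $\chi_0$ be a cutoff, invariant under this flow, which is supported near $\Gamma$ and equals $1$ in a smaller neighbourhood. With $\phi=\phi_{A,\Gamma}$ and $s(\theta)=\arg\theta\cdot(\be+i\be')$, set
\[\tilde\phi=\phi_0(t)+\chi_0(\theta)\big(\phi(t,s(\theta))-\phi_0(t)\big),\qquad u_0=e^{\lambda t}Ye^{i\tilde\phi}.\]
\begin{lemma}\label{CGO}
For $j\geq Cd^{-k}$ there is an odd solution $u_\infty=u_0-u_0^*+r_\infty$ of $\cL u_\infty=0$ on $Z$ with
\[j\|e^{-(\lambda+1/4)t}r_\infty\|+\|e^{-(\lambda+1/4)t}\nabla r_\infty\|\ld j^{1/2}.\]
\end{lemma}
\pf
We have $\cL_0(e^{\lambda t}Y)=0$, so
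\[e^{-\lambda t}\cL u_0=-2ijYe^{i\tilde\phi}\big[(\partial_t+iX)\tilde\phi+A_t+iA\cdot X\big]+F,\]
where
\[|F|\ld\big(|Y|+|\nabla Y-ijYX|\big)\big(e^{-|t|}+|\nabla\tilde\phi|+|\nabla\tilde\phi|^2+|\nabla^2\tilde\phi|\big).\]
By (\ref{dbar}) and the Lipschitz bound for $A$, the square bracket is $O_d(\varrho e^{-|t|})$. Now use (\ref{beam}), the invariance under $X$, lemma \ref{transport}, and the embedding $H^1\subset L^4$ on $\R\times\Gamma$. They give $\|e^{|t|/2-\lambda t}\cL u_0\|\ld j^{1/2}$. Take $r_\infty=-G_{\lambda+1/4}\cL(u_0-u_0^*)$. $\square$

\section{Replacing the Pole by Dirichlet Data in $E$}
Let $J$ be a large integer and let $\delta=e^{-C_0J}$, where $C_0$ is fixed below. Define
\[E_\delta=\Big\{a\in\partial\Omega:\ |E\cap B(a,\delta)|\geq\frac m{2|\partial\Omega|}\,|\partial\Omega\cap B(a,\delta)|\Big\}.\]
The density of $E$ in $\partial\Omega\cap B(a,\delta)$ is at most $1$, and its integral in $a$ is $|E|$. Hence
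\begin{equation}\label{big}
|E_\delta|\geq m/2.
\end{equation}
In this section $a\in E_\delta$ and $Cd^{-k}\leq j\leq J$. Put $T=\log(d/\delta)-3$, so that $T\geq C_0J/2$. In the dilated coordinates $y=e^{T-t}\theta$, the set $E\cap B(a,\delta)$ becomes a set
\[E'\subset\{y'\in\R^{n-1}:|y'|\leq e^{-2}\},\qquad|E'|\gtrsim1.\]
For $f\in L^\infty(E')$, let ${\cal P}f$ be $|y|^{(n-2)/2}$ times the half-space Poisson integral of $f$. This is the harmonic extension of $f$, written on $Z_+$. Let $\cal X$ be the space of elements of $H^{-1}(Z_+)$ supported in $t\geq T$, and let $\cL_0^{-1}$ be the Dirichlet inverse.

\begin{lemma}\label{electrode}
There is a linear map ${\cal X}\ni F\mapsto f\in L^\infty(E')$ such that $z=\cL_0^{-1}F-{\cal P}f$ satisfies
\[\|f\|_{L^\infty}+\|z\|\leq C^j\|F\|_{\cal X},\qquad\|z\|_{H^1(l-1<t<l)}\leq C^je^{(\lambda+1)(l-T)}\|F\|_{\cal X}\quad(l\leq T+1).\]
\end{lemma}
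\pf
For $t<T$, both $\cL_0^{-1}F$ and ${\cal P}f$ are sums of modes $e^{\mu_l(t-T)}Y_l(\theta)$, where $Y_l$ is an odd spherical harmonic of degree $l$. We choose $f$ so that their modes of degree at most $j$ agree.

Let $p=\sum_{l\leq j}|y|^lY_l$ be a harmonic polynomial which is odd in $y_n$. Green's formula gives
\[\int_{E'}f\,\partial_np\,dy'=\sum_{l\leq j}2\mu_l\int_{S^{n-1}_+}({\cal P}f)(T,\cdot)\,Y_l.\]
So we need $\int_{E'}f\partial_np=\ell(p)$ for all such $p$, where $\ell(p)$ is the right side with $\cL_0^{-1}F$ in place of ${\cal P}f$. Note that $|\ell(p)|\lesssim j\|F\|_{\cal X}\sup_{|y|=1}|p|$.

The Remez inequality \cite{BG} states that a polynomial of degree at most $j$ is bounded on the unit ball by $(C/|S|)^j$ times its supremum on any measurable subset $S$. Apply it to $p_1=\partial_np(\cdot,0)$, with $S$ the half of $E'$ where $|p_1|$ is smallest. This gives $\sup_{|y'|\leq1}|p_1|\leq C^j\|p_1\|_{L^2(E')}$. By the Bernstein-Walsh inequality, the same holds on any fixed complex polydisc, with a larger $C$. Since
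\[p=\sum_l\frac{(-1)^ly_n^{2l+1}}{(2l+1)!}\Delta_{y'}^lp_1,\]
Cauchy's estimates give $|\ell(p)|\leq C^j\|F\|_{\cal X}\|p_1\|_{L^2(E')}$.

By the Riesz theorem, $\ell$ is represented by $f=I_{E'}p_2$, where $p_2$ is a polynomial of degree less than $j$ depending linearly on $F$, and $\|f\|_{L^2}\leq C^j\|F\|_{\cal X}$. A second use of the Remez inequality bounds $\|f\|_{L^\infty}$. This bounds $z$ in $L^2(Z_+)$. It also bounds $z$ in $H^1(t<T+1)$, because $f$ is supported in $t\geq T+2$. For $t<T$ only modes with $\mu_l\geq\lambda+1$ remain, which gives the decay. $\square$\\

We now prove the main result of this part. Set $w_\pm=e^{\mp\lambda t-|t|/2}$.
\begin{proposition}\label{solutions}
If $C_0$ is large enough, there are Dirichlet data $f$ on $\partial\Omega$, with $|f|\leq e^{CJ^2}I_{E\cap B(a,\delta)}$, whose solution has the form $u=u_0-u_0^*+r$ on $Z_+$, where
\begin{align}
j\|w_+r\|+\|w_+\nabla r\|_{L^2(t<T+1)}&\ld j^{1/2},\label{rem}\\
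\|w_+u\|_{L^2(t>T)}+\|w_+\nabla u\|_{L^2(T<t<T+1)}&\ld e^{-J}.\label{end}
\end{align}
\end{proposition}
\pf
Let $\chi(t)$ be a cutoff equal to $1$ for $t\leq T$ and to $0$ for $t\geq T+1$. Let $\tau=\lambda+3/4$. For $F\in\cal X$, take $z$ from lemma \ref{electrode} and put
\[z_1=G_\tau(\chi{\cal V}z),\qquad SF=z-\chi z_1,\]
where $\chi{\cal V}z$ is extended as an odd function. The coefficients of $\cal V$ are $O_d(e^{-|t|})$. So lemma \ref{electrode} and proposition \ref{inverse} give
\[\|e^{-\tau(t-T)}z_1\|+\|e^{-\tau(t-T)}\nabla z_1\|\ld C^j\big\|e^{-|t|+(t-T)/4}\big\|_{L^2(\R)}\|F\|_{\cal X}\ld C^je^{-T/4}\|F\|_{\cal X}.\]
Moreover
\[\cL SF=F+(1-\chi^2){\cal V}z-[\cL,\chi]z_1.\]
The last two terms belong to $\cal X$. Writing ${\cal V}z=-2i\,{\rm div}(Az)+(i\,{\rm div}A+A^2+V)z$, we see that the first of them has norm $\ld e^{-T}\|z\|$. Therefore
\[\|\cL S-I\|_{{\cal X}\to{\cal X}}\ld C^je^{-T/4}.\]
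For large $C_0$ this norm is at most $1/2$, so $\cL S$ is invertible on $\cal X$. Set
\[F=(\cL S)^{-1}[\cL,\chi]u_\infty,\qquad u=\chi u_\infty-SF.\]
Then $\cL u=0$, and $u-{\cal P}f\in H^1_0(Z_+)$ for the $f$ associated with $F$. So $u$ is the solution with Dirichlet data $f$.

Lemma \ref{CGO} gives $\|F\|_{\cal X}\ld C^je^{(\lambda+1/4)T}$. Returning from the dilated half-space to $\Omega$ multiplies $f$ by $O(\delta^{-(n-2)/2})$. This proves the bound for $f$.

For $t<T+1$, the functions $e^{-\tau(t-T)}SF$ and $e^{-\tau(t-T)}\nabla SF$ have norm $\ld C^j\|F\|_{\cal X}$, and
\[w_+e^{\tau(t-T)}e^{(\lambda+1/4)T}=e^{-|t|/2+3t/4-T/2}\lesssim e^{-T/4}.\]
For $t>T$ we have $\|SF\|_{L^2(t>T)}\ld C^j\|F\|_{\cal X}$ and $w_+e^{(\lambda+1/4)T}\leq e^{-T/4}$. Thus $SF$ contributes $O_d(C^je^{-T/4})$ to all the norms in (\ref{rem}) and (\ref{end}). So do the restrictions of $u_0-u_0^*$ and $r_\infty$ to $t>T$. We fix $C_0$ so large that $C^Je^{-T/4}\leq e^{-J}$. Both estimates now follow from lemma \ref{CGO}. $\square$

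\section*{PART II - Estimate for the Magnetic Field}
\section{Integrals Over Two-Spheres}
Let $\epsilon=\|\Lambda_1-\Lambda_2\|_E$ and $a,b\in E_\delta$. Let $u$ be the solution of proposition \ref{solutions} for $(W_1,q_1)$. Apply the same proposition to $(-W_2,q_2)$, with $a$ and $b$ exchanged and the orientation of $\Gamma$ reversed. After multiplication by a bounded constant, it gives a solution $v=v_0-v_0^*+r'$. The mirror images of (\ref{rem}) and (\ref{end}) hold for $v$, with $w_-$ in place of $w_+$. The leading terms are
\[u_0=e^{\lambda t}Ye^{i\tilde\phi_1},\qquad v_0=e^{-\lambda t}\bar Ye^{-i\tilde\phi_2},\qquad\phi_l=\phi_{A_l,\Gamma}.\]

By lemma \ref{identity}, $|Q(u,v)|\leq e^{C_1J^2}\epsilon$ for a constant $C_1$. From now on $J$ is the largest integer with $e^{C_1J^2}\epsilon\leq1/J$, so that
\begin{equation}\label{data}
J\gtrsim|\log\epsilon|^{1/2},\qquad|Q(u,v)|\leq1/J.
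\end{equation}
We may assume that $J$ is large, since otherwise theorem \ref{main} follows from the a priori bounds. If $\epsilon=0$, every large $J$ is allowed.

We must separate a beam from its reflection. Let $c$ be the length of the projection of $e_n$ onto the plane of $\Gamma$, and put $\gamma=c\sqrt{1-c^2}$. We claim that
\begin{equation}\label{cross}
\int_{S^{n-1}}|Y||Y^*|\lesssim(\gamma^2j)^{-1/6}.
\end{equation}
Indeed, the reflection of the point $s\in\Gamma$ has distance $2\gamma|\cos(s-s_0)|$ from the plane of $\Gamma$, for some $s_0$. So on the set where $\varrho,\varrho^*\leq\kappa$, the angle $s(\theta)$ lies in a set of measure $\lesssim\kappa/\gamma$. This set therefore has $|Y|^2$-mass $\lesssim\kappa/\gamma$. On its complement we use (\ref{beam}). The integral is thus $\lesssim(\kappa/\gamma)^{1/2}+1/(\kappa\sqrt j)$, and we take $\kappa=(\gamma/j)^{1/3}$.

\begin{lemma}\label{sphere}
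For all distinct $a,b\in E_\delta$ and all $\Gamma$ with $\gamma>0$,
\[\big|e^{i\phi_{\alpha,\Gamma}(a)}-1\big|\ld(\gamma^2J)^{-1/6}.\]
\end{lemma}
\pf
The left side is bounded, so we may assume $J\geq Cd^{-k}$. Take $j=J$. The coefficients of $Q$ are $O_d(e^{-|t|})$, and $w_+w_-=e^{-|t|}$. So (\ref{rem}) gives
\[Q(u,v)=Q(u_0-u_0^*,v_0-v_0^*)+O_d(j^{1/2})=Q_Z(u_0,v_0)-Q_Z(u_0,v_0^*)+O_d(j^{1/2}),\]
where $Q_Z$ is the integral (\ref{usual}) taken over $Z$. By (\ref{beam}) and (\ref{cross}), $Q_Z(u_0,v_0^*)=O_d(j(\gamma^2j)^{-1/6})$. Write $\phi=\phi_1-\phi_2=\phi_{\alpha,\Gamma}$. Using (\ref{beam}) and then (\ref{dbar}), we have, up to $O_d(j^{1/2})$,
\begin{align*}
Q_Z(u_0,v_0)&=-2ij\int_Z(\alpha_t+i\alpha\cdot X)|Y|^2e^{i\tilde\phi}
=-\frac{ij}\pi\int_{\R\times\Gamma}(\alpha_t+i\alpha_s)e^{i\phi}\\
&=\frac j\pi\int_{\R\times\Gamma}(\partial_t+i\partial_s)e^{i\phi}=2j\big(e^{i\phi(a)}-1\big).
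\end{align*}
(Writing the integrand as a $\bar\partial$-derivative goes back to \cite{Sun,ER}.) Now divide by $j$ and use (\ref{data}). $\square$

\section{Choice of the Point at Infinity}
For $b\in\partial\Omega$, stereographic projection of $S^n$ from $b$ gives coordinates $x\in\R^n$ in which $\partial\Omega$ is $\R^{n-1}=\{x_n=0\}$. We call this the {\it chart of $b$}. A point $a\in\R^{n-1}$ has $d=2(1+|a|^2)^{-1/2}$, and the surfaces $\R\times\Gamma$ are the affine two-planes $\Pi$ through $a$. The number $\gamma$ depends only on the direction of $\Pi$.

Let $d\Pi$ be the invariant measure on affine two-planes. Let $\beta=1/(8n)$ and let $R$ be large. We call $\Pi$ {\it good} if $\gamma\geq R^{-\beta}$ and the line $\Pi\cap\R^{n-1}$ meets $E_\delta\cap\{R\leq|a|\leq2R^2\}$ in a set of length at least $R^{-2}/2$.

\begin{lemma}\label{good}
For every large $R$ there is $b\in E_\delta$ with the following property. In the chart of $b$, for all $1\leq L\leq R^\beta$, the planes which meet $B(0,L)$ and are not good have measure $\lesssim L^{n-2}R^{-\beta}$.
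\end{lemma}
\pf
Let $\Sigma\subset\partial\Omega$ be a circle. Call $b\in E_\delta\cap\Sigma$ {\it isolated} on $\Sigma$ if the points of $E_\delta\cap\Sigma$ at distance between $R^{-2}$ and $R^{-1}$ from $b$ form a set of length less than $R^{-2}$. Divide $\Sigma$ into $O(R)$ arcs of length at most $1/R$. An arc containing an isolated point meets $E_\delta$ in length $O(R^{-2})$. Hence the isolated points of $\Sigma$ have total length $O(1/R)$.

Let $R_1=2R^{2\beta}$. Choose $b$ uniformly on $\partial\Omega$. Then, in the chart of $b$, choose a line of $\R^{n-1}$ meeting $B(0,R_1)$, according to the normalized invariant measure. This line is a circle $\Sigma\ni b$ of length $\gtrsim1/R_1$ in $\partial\Omega$. The law of $(b,\Sigma)$ is rotation invariant, so given $\Sigma$, the point $b$ is uniform on $\Sigma$. The probability that $b$ is an isolated point is therefore $O(R_1/R)$.

By (\ref{big}) there is $b\in E_\delta$ for which the conditional probability is $O(R_1/R)$. The lines meeting $B(0,R_1)$ on which this $b$ is isolated then have measure $O(R_1^{n-1}/R)=O(R^{-1/2})$.

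A plane with $\gamma\geq R^{-\beta}$ which meets $B(0,L)$ cuts $\R^{n-1}$ in a line meeting $B(0,R_1)$. The plane is good unless $b$ is isolated on that line. The image of $d\Pi$ under $\Pi\mapsto\Pi\cap\R^{n-1}$ is invariant and locally finite, so it is a multiple of the invariant measure on lines. Finally, the directions with $\gamma<R^{-\beta}$ have measure $O(R^{-\beta})$. $\square$\\

We will invert the two-plane transform by a local formula (see \cite{H}). If $h\in C^\infty_c(\R^n)$ and $F=O(\langle x\rangle^{-3})$, then
\begin{equation}\label{inv}
\int hF\,dx=c_n\int\Big(\int_\Pi\Delta h\Big)\Big(\int_\Pi F\Big)d\Pi.
\end{equation}
If $h$ and $F$ are vector fields and ${\rm div}\,h=0$, then
\begin{equation}\label{invvec}
\int h\cdot F\,dx=c_n'\int\Big(\int_\Pi\Delta h\Big)^{\rm tan}\cdot\Big(\int_\Pi F\Big)^{\rm tan}d\Pi,
\end{equation}
where ${\rm tan}$ denotes projection onto the direction of $\Pi$. To check these, average $\int_\Pi\Delta h$ over the planes through $x$. By the Fourier slice theorem the result is a nonzero multiple of $h(x)$. In the vector case one also uses that $\hat h(\xi)\perp\xi$, so that its average projection onto the two-planes in $\xi^\perp$ is $\frac2{n-1}\hat h(\xi)$. Fubini's theorem then gives both formulas.

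\section{Proof of the Estimate for the Magnetic Field}
\begin{proposition}\label{magnetic}
There is $\sigma_1=\sigma_1(n)>0$ such that $\|d\alpha\|_{H^{-1}(S^n)}\lesssim J^{-\sigma_1}$.
\end{proposition}
\pf
Let $R=J^{1/k}$ with $k$ large, and work in the chart of the point $b$ from lemma \ref{good}. For $\zeta\in\R^n$, the function $\psi_0=\zeta\cdot x/(1+|x|^2)$ is smooth on $S^n$. We choose $|\zeta|\lesssim1$ so that $\alpha'=\alpha-d\psi_0$ vanishes at $b$. Since $\alpha'$ is Lipschitz on $S^n$, it is $O(\langle x\rangle^{-3})$ in the chart.

Let $\Pi$ be a good plane meeting $B(0,L)$, where $L\leq R^\beta$. Pick $a\in\Pi\cap E_\delta$ with $R\leq|a|\leq2R^2$. Let $\be,\be'$ be an orthonormal frame of $\Pi$ with $\be$ along $\Pi\cap\R^{n-1}$. Orient $\Gamma$ so that $z=x\cdot(\be+i\be')$ is holomorphic in $t+is$. Then $\phi=\phi_{\alpha,\Gamma}$ is the solution of $\bar\partial\phi=-\alpha^{0,1}$ on $\Pi$ which vanishes at infinity:
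\[\phi(z)=-\psi_0-\frac1{2\pi}\int_\Pi\frac{\alpha'\cdot(\be+i\be')}{z-z'}\,dA(z').\]
The line $\Pi\cap\R^{n-1}$ passes within $2R^{2\beta}$ of the origin, so $z(a)\psi_0(a)=\zeta\cdot\be+O(R^{2\beta-1})$. Also $z/(z-z')=1+z'/(z-z')$, and $\int\langle z'\rangle^{-2}|z-z'|^{-1}dA(z')\lesssim|z|^{-1}\log|z|$ for large $|z|$. Hence
\[z(a)\phi(a)=-\zeta\cdot\be-\frac1{2\pi}\int_\Pi\alpha'\cdot(\be+i\be')+O(R^{-1/2}).\]
In particular $\phi(a)=O(1/R)$. For large $k$, lemma \ref{sphere} gives $|e^{i\phi(a)}-1|\lesssim R^{-3}$, and so $|\phi(a)|\lesssim R^{-3}$. As $|z(a)|\leq2R^2$ and $\alpha'$ is real, we obtain
\begin{equation}\label{plane}
\Big|\Big(\int_\Pi\alpha'\Big)^{\rm tan}+2\pi(\zeta\cdot\be)\be\Big|\lesssim R^{-1/2}.
\end{equation}
On the planes which are not good, the left side is bounded.

Let $h$ be a smooth divergence-free field supported in $B(0,L)$, and apply (\ref{invvec}) with $F=\alpha'$. The vector $(\zeta\cdot\be)\be$ depends only on the direction of $\Pi$, and $\int_{\R^n}\Delta h=0$. So we may add $2\pi(\zeta\cdot\be)\be$ to the second factor without changing the integral. Then (\ref{plane}) and lemma \ref{good} give
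\[\Big|\int h\cdot\alpha\Big|=\Big|\int h\cdot\alpha'\Big|\lesssim L^nR^{-\beta}\|h\|_{C^2}.\]

Take $h$ to be the divergence of a 2-form. This bounds the pairing of $d\alpha$ with 2-forms supported in $B(0,L)$. Now let a test form have norm $1$ in $H^1(S^n)$. Mollify it at scale $1/L$ and cut it off within distance $C/L$ of $b$. This changes it by $O(1/L)$ in $L^1$, and $d\alpha$ is bounded. Therefore
\[\|d\alpha\|_{H^{-1}(S^n)}\lesssim L^{-1}+L^kR^{-\beta}.\]
We finish by taking $L$ to be a small power of $R$. $\square$

\section*{PART III - Estimate for the Electric Potential}
\section{Removing the Magnetic Terms}
As in \cite{T}, we use the Hodge decomposition to pass from $d\alpha$ to $\alpha$. The coexact part of $\alpha$ on $S^n$ has $L^2$ norm $\lesssim J^{-\sigma_1}$. Mollify the decomposition by averaging over rotations, at scale $\eta=J^{-\sigma_1/(n+1)}$. This changes $\alpha$ by $O(\eta)$, and the mollified coexact part is $O(\eta)$ in $C^1$. Taking even parts, we get a real even function $\psi$ on $S^n$ with
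\begin{equation}\label{gauge}
\|d\psi\|_{C^1(S^n)}\lesssim1,\qquad\|\alpha-d\psi\|_{L^\infty(S^n)}\lesssim\eta.
\end{equation}
We may assume $\eta\geq J^{-1/6}$. We keep the same $J$, $\delta$ and $E_\delta$, but now use beams of the lower order $j=\lfloor\eta^{-1/2}\rfloor$.

\begin{lemma}\label{electric}
For all distinct $a,b\in E_\delta$,
\[\int\Big|\int_{\R\times\Gamma}(V_1-V_2)\Big|^2d\Gamma\ld j^{-1/3},\]
where $d\Gamma$ is the invariant probability measure on great circles.
\end{lemma}
\pf
We may assume $j\geq Cd^{-k}$, and we normalize $\psi(b)=0$. By lemma \ref{transport} and (\ref{gauge}),
\begin{equation}\label{phase}
\phi_{\alpha,\Gamma}=-\psi+O(\eta)\quad\hbox{on }\R\times\Gamma.
\end{equation}
Lemma \ref{sphere}, for one circle with $\gamma=1/2$, now shows that $\psi(a)=2\pi l+O_d(\eta)$ for an integer $l$.

Subtract from $\psi$ the constant $\psi(a)-2\pi l$ times a smooth step in $t$, which rises from $0$ to $1$ on $[-1,1]$. Then use cutoffs on $T<|t|<T+1$ to make the result equal to $2\pi l$ for $t\geq T+1$ and to $0$ for $t\leq-T-1$. Call the new function $\psi_1$, and let $\alpha_1=\alpha-d\psi_1$. Then
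\[|\alpha_1|\ld\eta e^{-|t|}\ \hbox{ for }|t|\leq T,\qquad|\alpha_1|+|\nabla\alpha_1|\ld e^{-|t|}\ \hbox{ everywhere}.\]

The function $e^{i\psi_1}u$ is a solution for $(W_1-\nabla\psi_1,q_1)$. Since $e^{i\psi_1}=1$ near the supports of both Dirichlet data, this change of gauge does not affect the pairing in lemma \ref{identity}. We apply that lemma in the new gauge. We estimate the terms containing $\alpha_1$ by (\ref{rem}) for $|t|\leq T$, and by (\ref{end}) for $|t|>T$. With (\ref{data}) this gives
\[\Big|\int_{Z_+}(V_1-V_2)e^{i\psi_1}uv\Big|\ld J^{-1}+j\eta+je^{-J}\lesssim j^{-1}.\]
By (\ref{phase}), $e^{i\psi_1}u_0v_0=|Y|^2(1+O_d(\eta+\varrho))$ for $|t|\leq T$. Put $G(\theta)=\int_\R(V_1-V_2)dt$, so that $|G|\ld1$. Then (\ref{beam}), (\ref{rem}) and (\ref{cross}) give
\[|B_jG(\Gamma)|\ld(\gamma^2j)^{-1/6},\qquad\hbox{where }B_jG(\Gamma)=\int_{S^{n-1}}G|Y|^2.\]
Since $\gamma^{-2/3}$ is integrable in $\Gamma$, we get $\|B_jG\|_{L^2(d\Gamma)}\ld j^{-1/6}$.

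It remains to replace $B_jG(\Gamma)$ by the mean $BG(\Gamma)$ of $G$ over $\Gamma$. The operator $B^*B$ has kernel $C(\sin{\rm dist})^{2-n}$ and so gains one derivative. Hence $B:H^{-1/2}\to L^2$ is bounded. Let $G_\kappa$ be a smooth average of $G$ over the rotations within $\kappa$ of the identity. Then $G_\kappa$ has Lipschitz constant $\ld1/\kappa$, and $\|G-G_\kappa\|_{H^{-1/2}}\ld\kappa^{1/2}$. Also $\|B_jG_\kappa\|\leq\|B_jG\|$, because $B_j$ commutes with rotations. By (\ref{beam}),
\[\|BG\|\leq\|B(G-G_\kappa)\|+\|(B-B_j)G_\kappa\|+\|B_jG_\kappa\|\ld\kappa^{1/2}+\kappa^{-1}j^{-1/2}+j^{-1/6}.\]
Take $\kappa=j^{-1/3}$. $\square$

\section{Proof of the Theorems}
\noindent{\bf Proof of Theorem \ref{main}}\\
The estimate for the magnetic field follows from proposition \ref{magnetic} and (\ref{data}).

For the electric potential, let $R$ be a small power of $j$, and choose $b$ by lemma \ref{good} for this $R$. In the chart of $b$, the difference of the potentials is a function $\tilde q=O(\langle x\rangle^{-4})$. By conformal invariance, $\int_\Pi\tilde q=\int_{\R\times\Gamma}(V_1-V_2)$.

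Integrate lemma \ref{electric} over $a\in E_\delta\cap\{|a|\leq2R^2\}$. For a fixed direction of $\Pi$, Lebesgue measure $da$ on $\R^{n-1}$ dominates the product of length on $\Pi\cap\R^{n-1}$ and Lebesgue measure on the set of parallel planes. By the definition of a good plane,
\[\int_{\Pi\ {\rm good}}\Big|\int_\Pi\tilde q\Big|^2d\Pi\lesssim R^kj^{-1/3}\leq R^{-1},\]
if $R$ is a sufficiently small power of $j$. The plane integrals of $\tilde q$ are bounded. So for smooth $h$ supported in $B(0,L)$, with $L\leq R^\beta$, formula (\ref{inv}) and lemma \ref{good} give
\[\Big|\int h\tilde q\Big|\lesssim L^nR^{-\beta}\|h\|_{C^2}.\]
We mollify and cut off as in the proof of proposition \ref{magnetic}. This bounds $\|q_1-q_2\|_{H^{-1}(\Omega)}$ by a constant times a negative power of $R$. Since $R$ is comparable to a power of $J$, and all exponents depend only on $n$, the theorem follows from (\ref{data}). $\square$\\

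\noindent{\bf Proof of Theorem \ref{unique}}\\
Suppose that $\|\Lambda_1-\Lambda_2\|_E=0$. Letting $J\to\infty$ above gives $q_1=q_2$ and $d\alpha=0$. So $\alpha=d\psi$, with $\psi$ real and in $W^{2,\infty}$. Any two density points $a,b$ of $E$ belong to $E_\delta$ for all small $\delta$. Since $\phi_{\alpha,\Gamma}(a)=\psi(b)-\psi(a)$, lemma \ref{sphere} gives $e^{i\psi(a)}=e^{i\psi(b)}$. After subtracting a constant from $\psi$, we have $e^{i\psi}=1$ almost everywhere on $E$.

Conversely, suppose that $q_1=q_2$ and that such a $\psi$ exists. Multiplication by $e^{i\psi}$ takes solutions for $(W_1,q_1)$ to solutions for $(W_2,q_2)$. Hence $\langle\Lambda_1f,g\rangle=\langle\Lambda_2(e^{i\psi}f),e^{-i\psi}g\rangle$, and this equals $\langle\Lambda_2f,g\rangle$ when $f$ and $g$ vanish outside $E$. $\square$

\begin{thebibliography}{99}
\bibitem{A} G. Alessandrini, Stable determination of conductivity by boundary measurements, Appl. Anal. 27 (1988).
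\bibitem{AK} G. Alessandrini, K. Kim, Single-logarithmic stability for the Calder\'on problem with local data, J. Inverse Ill-Posed Probl. 20 (2012).
\bibitem{BJ} H. Ben Joud, A stability estimate for an inverse problem for the Schr\"odinger equation in a magnetic field from partial boundary measurements, Inverse Problems 25 (2009).
\bibitem{BW} J. Bourgain, T. Wolff, A remark on gradients of harmonic functions in dimension $\geq3$, Colloq. Math. 60/61 (1990).
\bibitem{BG} Yu. Brudnyi, M. Ganzburg, On an extremal problem for polynomials in $n$ variables, Math. USSR Izv. 7 (1973).
\bibitem{BU} A. Bukhgeim, G. Uhlmann, Recovering a potential from partial Cauchy data, Comm. PDE 27 (2002).
\bibitem{CDR} P. Caro, D. Dos Santos Ferreira, A. Ruiz, Stability estimates for the Calder\'on problem with partial data, arXiv:1405.1217.
\bibitem{CFKU} C. C\^arstea, A. Feizmohammadi, K. Krupchyk, G. Uhlmann, The anisotropic Calder\'on problem and its linearizations from local boundary measurements, arXiv:2612.32591.
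\bibitem{FKSU} D. Dos Santos Ferreira, C. Kenig, J. Sj\"ostrand, G. Uhlmann, Determining a magnetic Schr\"odinger operator from partial Cauchy data, Comm. Math. Phys. 271 (2007).
\bibitem{ER} G. Eskin, J. Ralston, Inverse scattering problem for the Schr\"odinger equation with magnetic potential at a fixed energy, Comm. Math. Phys. 173 (1995).
\bibitem{FK} A. Feizmohammadi, K. Krupchyk, Complex geometric optics and the local Calder\'on problem, arXiv:2612.48908.
\bibitem{HW} H. Heck, J.-N. Wang, Stability estimates for the inverse boundary value problem by partial Cauchy data, Inverse Problems 22 (2006).
\bibitem{HW2} H. Heck, J.-N. Wang, Optimal stability estimate of the inverse boundary value problem by partial measurements, arXiv:0708.3289.
\bibitem{H} S. Helgason, The Radon Transform, 2nd ed., Birkh\"auser, 1999.
\bibitem{HPS} N. Hyv\"onen, P. Piiroinen, O. Seiskari, Point measurements for a Neumann-to-Dirichlet map and the Calder\'on problem in the plane, arXiv:1204.0346.
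\bibitem{I} V. Isakov, On uniqueness in the inverse conductivity problem with local data, Inverse Probl. Imaging 1 (2007).
\bibitem{KS} C. Kenig, M. Salo, The Calder\'on problem with partial data on manifolds and applications, Anal. PDE 6 (2013).
\bibitem{KSU} C. Kenig, J. Sj\"ostrand, G. Uhlmann, The Calder\'on problem with partial data, Ann. of Math. 165 (2007).
\bibitem{KLU} K. Krupchyk, M. Lassas, G. Uhlmann, Inverse problems with partial data for a magnetic Schr\"odinger operator in an infinite slab and on a bounded domain, arXiv:1104.0789.
\bibitem{M} N. Mandache, Exponential instability in an inverse problem for the Schr\"odinger equation, Inverse Problems 17 (2001).
\bibitem{NSU} G. Nakamura, Z. Sun, G. Uhlmann, Global identifiability for an inverse problem for the Schr\"odinger equation in a magnetic field, Math. Ann. 303 (1995).
\bibitem{NU} G. Nakamura, G. Uhlmann, Global uniqueness for an inverse boundary problem arising in elasticity, Invent. Math. 118 (1994).
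\bibitem{O} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, September 2026.
\bibitem{P} L. Potenciano-Machado, Optimal stability estimates for a magnetic Schr\"odinger operator with local data, arXiv:1610.04399.
\bibitem{PRT} L. Potenciano-Machado, A. Ruiz, L. Tzou, Stability estimates for the magnetic Schr\"odinger operator with partial measurements, arXiv:2009.12866.
\bibitem{Sa} M. Salo, Semiclassical pseudodifferential calculus and the reconstruction of a magnetic field, Comm. PDE 31 (2006).
\bibitem{Sun} Z. Sun, An inverse boundary value problem for Schr\"odinger operators with vector potentials, Trans. Amer. Math. Soc. 338 (1993).
\bibitem{SU} J. Sylvester, G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, Ann. of Math. 125 (1987).
\bibitem{T} L. Tzou, Stability estimates for coefficients of magnetic Schr\"odinger equation from full and partial boundary measurements, Comm. PDE 33 (2008).
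\bibitem{Wa} W. Wang, A remark on gradients of harmonic functions, Rev. Mat. Iberoam. 11 (1995).
\bibitem{ZY} X. Zhao, G. Yuan, Stability estimates for the magnetic Schr\"odinger equation with partial data, arXiv:2612.08549.
\end{thebibliography}
\end{document}
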